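\documentclass{article}
\usepackage[a4paper,margin=.9in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
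\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\st}{\text{-}\mathrm{s}}

\title{Crepant resolutions of 2-Calabi--Yau moduli spaces\\ via variation of stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
Let $X$ be a component, containing a simple object, of the moduli space of a 2-Calabi--Yau abelian category (e.g., of a multiplicative quiver variety). We prove that every projective crepant partial resolution of $X$ is again a moduli space: it is the GIT quotient of the moduli stack with respect to a line bundle. The only exceptions are the ten-dimensional spaces of O'Grady type. Projective symplectic resolutions then correspond to chambers of a finite hyperplane arrangement.

For $\GL_n$-character varieties of punctured surfaces, in any genus and with arbitrary conjugacy classes, we show that King stability parameters suffice, and we compute the arrangement from the root system. As an application we exhibit a character variety most of whose locally projective symplectic resolutions are not projective.
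\end{abstract}

\section{Introduction}

Let $X$ be a singular moduli space carrying a symplectic form. Refining the notion of stability produces a new moduli space with a crepant morphism to $X$. One would like to know whether every projective crepant partial resolution of $X$ is obtained in this way, and how many there are.

For moduli of complexes on K3 surfaces with primitive Mukai vector, this is answered by Bayer and Macr\`i \cite{BM14}. For framed conical quiver varieties with a simple representation, it is answered by Bellamy, Craw and Schedler \cite{BCS22}. Kaplan and Schedler \cite{KS24} developed a theory of gluing local resolutions in order to extend the latter classification to multiplicative quiver varieties. They obtain the extension for parameters $q=1$ and $\theta=0$, under the hypotheses of \cite{BCS22} and a connectedness assumption. For general moduli spaces in 2-Calabi--Yau categories they embed the set of resolutions in a product of local sets \cite[Sections 4.4, 4.5]{KS24}.

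In this paper we answer the question for all of these spaces outside one ten-dimensional type. Here are two instances of the answer.

\begin{exam}\label{ex:unip}
Let $X$ be the moduli space of rank $n$ local systems on a once-punctured surface of genus $g\ge2$, with unipotent monodromy at the puncture. Its projective symplectic resolutions are in bijection with the regions into which the hyperplanes $\sum_{i\in S}w_i=0$, for $\emptyset\ne S\subsetneq\{1,\dots,n\}$, cut the cone
\[
w_1<\dots<w_n,\qquad w_1+\dots+w_n=0 .
\]
For $n=2,3,4$ there are $1,2,4$ of them.
\end{exam}

\begin{exam}\label{ex:six}
Let $X$ be the moduli space of six traceless matrices in $\SL_2(\bC)$ with product $1$. It has $2^{16}=65536$ locally projective symplectic resolutions. The projective ones correspond to the chambers of sixteen hyperplanes in $\bQ^6$, so there are at most $9888$ of them.
\end{exam}

We work in the following setting. Notation for quivers is recalled in Section \ref{ss:recall}.

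\begin{defn}\label{d:2cy}
Let $\cA$ be a $\bC$-linear abelian category of finite length, whose objects form an algebraic stack $\fM$. Suppose there is a good moduli space $\pi:\fM\to M$ whose points are the semisimple objects and whose connected components are separated and of finite type. We call $M$ a \emph{2-Calabi--Yau moduli space} if:
\begin{itemize}
\item[(1)] direct sum defines a finite morphism $M\times M\to M$;
\item[(2)] $M$ carries a locally constant, symmetric, biadditive pairing $(-,-)$;
\item[(3)] for each point $x=\bigoplus_i S_i^{\oplus d_i}$, with the $S_i$ distinct and simple, $((S_i,S_j))_{i,j}$ is the Cartan matrix of a quiver $Q_x$. Moreover, $\fM$ is isomorphic to the stack $[N/G]$ of $d_x:=(d_i)$-dimensional modules for the preprojective algebra of $Q_x$, over a common \'etale neighborhood of $x\in M$ and $0\in N/\!/G$, compatibly with $\Aut(x)=G$.
\end{itemize}
We call a neighborhood as in (3) a \emph{chart}.
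\end{defn}

For moduli of objects in 2-Calabi--Yau categories, the pairing is the Euler form and (3) is Davison's theorem \cite[Theorem 5.11]{Dav21}; see also \cite{DHS22}. The definition covers additive and multiplicative quiver varieties with arbitrary parameters, character varieties, Higgs bundles, and semistable sheaves on K3 and abelian surfaces.

Let $X$ be a component of $M$ containing a simple object, and let $\fX=\pi^{-1}(X)$. A line bundle $\cL$ on $\fX$ has \emph{weight zero} if scalar automorphisms act trivially on it. It defines a GIT quotient
\[
X_\cL:=\Proj_X\bigoplus_{k\ge0}\pi_*\cL^{k},
\]
the moduli space of $\cL$-semistable objects. We say that $X$ has \emph{O'Grady type} if $\dim X=10$ and $X$ contains a point of the form $z\oplus z$. Our main result is:

\begin{thm}\label{t:main}
Suppose that $X$ does not have O'Grady type. Then the projective crepant partial resolutions of $X$ are exactly the morphisms $X_\cL\to X$, for $\cL$ a line bundle of weight zero on $\fX$.
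\end{thm}

The exception is necessary. In O'Grady type every $X_\cL$ is singular, while O'Grady's blow-up gives symplectic resolutions \cite{LS06}. Components without a simple object are products of symmetric powers, and their resolutions reduce to the case above and to results of \cite{KS24}; see Section \ref{ss:decomp}.

To count resolutions, note that $\Aut(x)=\prod_i\GL_{d_i}$ acts on the fiber of $\cL$ by a character, which we record as a vector $\theta_x$ with $\theta_x\cdot d_x=0$. The families $\theta=(\theta_x)_{x\in X}$ obtained in this way span a finite-dimensional $\bQ$-vector space $\Theta(X)$. The quotient $X_\cL$ depends only on $\theta$, and we denote it by $X_\theta$.

A \emph{root splitting} of a dimension vector is an expression of it as a sum of two positive roots. Each root splitting $d_x=e+e'$ defines a \emph{wall} $\{\theta:\theta_x\cdot e=0\}$ in $\Theta(X)$. The wall is \emph{divisorial} if it is defined by a splitting with $(e,e')=-2$.

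\begin{thm}\label{t:chambers}
Suppose that $X$ does not have O'Grady type. There are finitely many walls, and $X$ has a projective symplectic resolution if and only if no wall is all of $\Theta(X)$. In that case, fix a chamber $F$ of the arrangement of divisorial walls. Then $\theta\mapsto X_\theta$ is a bijection from the chambers of the full arrangement contained in $F$ to the isomorphism classes of projective symplectic resolutions of $X$.
\end{thm}

For character varieties we make everything explicit. Given $g\ge0$ and conjugacy classes $C_1,\dots,C_r\subset\GL_n(\bC)$, with $r\ge1$, put
\begin{equation}\label{e:char}
X=\Big\{(U_i,V_i,A_j)\in\GL_n^{2g}\times\prod_j\overline{C_j}\ \Big|\ \prod_i[U_i,V_i]\prod_jA_j=1\Big\}/\!/\GL_n .
\end{equation}
These data determine a comet-shaped quiver with vertex set $I$, a dimension vector $\alpha$, and a parameter $q\in(\bC^\times)^I$; see Section \ref{ss:char}. Let $K=\{\beta\in\bZ^I: q^\beta=1\}$. A King stability parameter $\theta\in\alpha^\perp\subset\bQ^I$ defines an element of $\Theta(X)$.

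\begin{thm}\label{t:char}
Suppose there is an irreducible local system with monodromies in the classes $C_j$. Then $X$ has O'Grady type if and only if $\alpha\in2K$ and $\dim X=10$, and the following hold.
\begin{itemize}
\item[(a)] Outside O'Grady type, every projective crepant partial resolution of $X$ is $X_\theta$ for some $\theta\in\alpha^\perp$.
\item[(b)] $X$ has a projective symplectic resolution if and only if $\alpha$ is indivisible in $K$ or $X$ has O'Grady type.
\item[(c)] If $\alpha$ is indivisible in $K$, the bijection of Theorem \ref{t:chambers} holds for the arrangement in $\alpha^\perp$ of the hyperplanes $\beta^\perp$, where $\alpha=\beta+\gamma$ is a root splitting with $\beta\in K$. The divisorial walls are those with $(\beta,\gamma)=-2$.
\end{itemize}
\end{thm}

The new content lies in (a) and (c). Much of (b) is due to Schedler and Tirelli \cite{ST19} and to Kaplan and Schedler \cite{KS23}, and our proofs of (b) and (c) use Shu's theorem that $X$ is irreducible \cite{Shu26}. Parts (a) and (c) impose no condition on the eigenvalues. They contain the rank two unipotent classification of \cite[Section 4.4]{KS24}.

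The idea of the proof of Theorem \ref{t:main} is to glue line bundles on $\fX$ in place of resolutions of $X$. Over the du Val locus this is the McKay correspondence, once one has a Weyl chamber invariant under monodromy. Such a chamber exists outside O'Grady type. To extend over the deeper strata we show that the stable locus in the zero fiber of the moment map has no cohomology in degrees one and two. This takes the place of Kirwan surjectivity in \cite{BCS22}, and needs neither a framing nor indivisibility. (A result on the linearization map for deformed quiver varieties, by an analysis of codimension three singularities, is announced in \cite{BCS22}.) For Theorem \ref{t:char}(a) we add a puncture, and thereby reduce to a theorem on smooth moduli spaces.

Two questions remain open here. We do not list the resolutions in O'Grady type. Also, for multiplicative quiver varieties other than character varieties, Theorems \ref{t:main} and \ref{t:chambers} apply, but we do not express the walls in terms of roots; see Section \ref{ss:mqv}.

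Section \ref{s:local} treats conical quiver varieties. Section \ref{s:global} proves Theorems \ref{t:main} and \ref{t:chambers}. Section \ref{s:examples} proves Theorem \ref{t:char} and works out the examples.

\subsection{Conventions}
We work algebraically over $\bC$, allowing algebraic spaces, and moduli spaces are given their reduced structure. A \emph{crepant partial resolution} is a proper birational morphism $f:Y\to X$ with $Y$ normal and $K_Y=f^*K_X$. It is a \emph{symplectic resolution} if $Y$ is smooth. Isomorphisms of resolutions are taken over $X$. Cohomology is singular cohomology with rational coefficients unless otherwise indicated.

\section{Quiver singularities}\label{s:local}

\subsection{Roots, walls and codimension two strata}\label{ss:recall}

Let $Q$ be a quiver with vertex set $I$ and coordinate vectors $\varepsilon_i$. Its Cartan form and the function $p$ are
\[
(d,e)=2\sum_i d_ie_i-\sum_{a:i\to j}(d_ie_j+d_je_i),\qquad p(d)=1-\tfrac12(d,d).
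\]
For a decomposition $d=e_1+\dots+e_k$ we write
\begin{equation}\label{e:delta}
\Delta:=p(d)-\sum_jp(e_j)=1-k-\tfrac12\sum_j(e_j,d-e_j).
\end{equation}

For $d\in\bN^I$, let $R$ be the space of $d$-dimensional representations of $Q$, let $G=\prod_i\GL_{d_i}$, and let $\mu$ be the moment map on $T^*R$. Put $N_\lambda=\mu^{-1}(\lambda)$ and $N=N_0$. Let $\Theta_d=d^\perp\subset\bQ^I$. An integral $\theta\in\Theta_d$ gives a line bundle $L_\theta$ of weight zero on $[N/G]$. We choose signs so that a module is $L_\theta$-stable when $\theta$ is negative on its proper nonzero submodules \cite{Kin94}. Write $N^{\theta\st}$ for the stable locus, $Z_\theta=N/\!/_\theta G$, and $Z_\theta^s=N^{\theta\st}/G$. Let $\Sigma(Q)$ be the set of $d$ for which $N$ contains a simple module.

We use the following known facts.
\begin{itemize}
\item[(Q1)] \cite[Theorems 1.2, 5.6]{CB01} If $d\in\Sigma(Q)$, then $d$ is a root and $N$ is a reduced, irreducible complete intersection of dimension $d\cdot d-1+2p(d)$. Moreover, $\Delta\ge1$ for every decomposition of $d$ into at least two nonzero vectors of $\bN^I$. In particular $(e,d-e)\le-2$ for $0<e<d$.
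\item[(Q2)] \cite[Section 6]{CB03} The points of $N_\lambda$ whose distinct composition factors have dimensions $e_1,\dots,e_k$ form a set of dimension at most $d\cdot d-1+p(d)+\sum_jp(e_j)$.
\item[(Q3)] \cite{CB03,BS21} When nonempty, $Z_\theta$ is irreducible with symplectic singularities, and so is normal with rational singularities. The polystable modules whose distinct stable summands have dimensions $e_1,\dots,e_k$ form strata of dimension $2\sum_jp(e_j)$, and each $e_j$ is a root. If $d$ is a root, then $Z_\theta$ is nonempty of dimension at least $2p(d)$. If $d\in\Sigma(Q)$, then $Z_\theta\to Z_0$ is a projective crepant partial resolution with smooth locus $Z_\theta^s$.
\item[(Q4)] \cite{Kro89,CS98} Let $Q$ be extended Dynkin without loops, let $d=\delta$ be the minimal imaginary root, and let $\theta$ lie in an open Weyl chamber. Then $Z_\theta$ is the minimal resolution of the du Val singularity $Z_0$. Taking the degrees of $L_\eta$ on the exceptional curves identifies $\Theta_\delta\cap\bZ^I$ with $\bZ^{|I|-1}$. The bundle $L_\eta$ is nef exactly when $\eta$ lies in the closure of the chamber.
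\item[(Q5)] \cite[Corollary 0.2]{Nam22} An exceptional divisor of a projective crepant partial resolution of a symplectic singularity has image of codimension two.
\end{itemize}

The O'Grady exception comes from the next computation.

\begin{lem}\label{l:num}
Let $d=e_1+\dots+e_k$, where $k\ge2$ and the $e_j$ are positive integer multiples of one integral vector $d'$. If $\Delta\ge1$, then $\Delta\ge2$ unless $d=2d'$ and $p(d')=2$.
\end{lem}
\begin{proof}
Write $e_j=m_jd'$. Then $\Delta=1-k+2(p(d')-1)\sum_{i<j}m_im_j$. So $p(d')\ge2$ and $\Delta\ge(k-1)^2$. The value $1$ requires $k=2$, $m_1=m_2=1$ and $p(d')=2$.
\end{proof}

\begin{lem}\label{l:roots}
Let $\beta_1,\dots,\beta_k$ be positive roots of $Q$ whose Gram matrix is the Cartan matrix of a quiver $Q'$. If $e$ is a positive root of $Q'$, then $\beta=\sum_ie_i\beta_i$ is a positive root of $Q$.
\end{lem}
\begin{proof}
The simple reflections of $Q'$ correspond to reflections in real roots of $Q$. So we may assume that $e$ is a coordinate vector, in which case there is nothing to prove, or that $e$ lies in the fundamental region. In the second case discard the $\beta_i$ with $e_i=0$, so that $Q'$ is connected and $(\beta,\beta_i)\le0$ for all $i$.

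If $(\beta,\varepsilon_v)>0$ for some vertex $v$, then no $\beta_i$ equals $\varepsilon_v$. Reflecting at $v$ thus keeps all the $\beta_i$ positive, and it lowers the height of $\beta$. After finitely many steps $(\beta,\varepsilon_v)\le0$ for all $v$. The support of $\beta$ is connected because $Q'$ and the supports of the $\beta_i$ are. Hence $\beta$ lies in the fundamental region.
\end{proof}

\begin{lem}\label{l:walls}
Let $d\in\Sigma(Q)$ and $\eta\in\Theta_d$. Then $Z_\eta$ is singular if and only if $\eta\cdot e=0$ for a root splitting $d=e+e'$. It is singular in codimension two if and only if there is such a splitting with $(e,e')=-2$.
\end{lem}
\begin{proof}
Given such a splitting, direct sums of semistable modules of dimensions $e$ and $e'$ form a set of singular points of dimension at least $2p(e)+2p(e')$, by (Q3). This number is $2p(d)-2$ when $(e,e')=-2$.

Conversely, a singular point decomposes $d$ into $k\ge2$ positive roots killed by $\eta$, with $\Delta=1$ if its stratum has codimension two. Since $\Delta\ge1$, formula \eqref{e:delta} shows that two of these roots have negative pairing. If $k>2$, replace these two by their sum. This is a root by Lemma \ref{l:roots}, and $\Delta$ does not increase. We end with $k=2$, where $\Delta=-1-(e,e')$.
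\end{proof}

The next description is due to Bellamy and Schedler \cite{BS21}. We include the short proof.

\begin{lem}\label{l:duval}
Let $d\in\Sigma(Q)$ have full support, and suppose that the stratum of $0\in Z_0$ has codimension two. Then loops occur only at vertices with $d_i=1$, and deleting them leaves an extended Dynkin quiver with $d=\delta$. Thus $[N/G]$ is the product of an affine space and a stack as in (Q4).
\end{lem}
\begin{proof}
Let $g_i=p(\varepsilon_i)$ be the number of loops at $i$, so that $p(d)-\sum g_i=1$. By \eqref{e:delta} and (Q1) we have $p(d)-\sum d_ig_i\ge1$, with equality only if $(\varepsilon_i,d-\varepsilon_i)=-2$ for all $i$. Hence equality holds, and $d_i=1$ whenever $g_i>0$. After deleting the loops, $(\varepsilon_i,d)=0$ for all $i$. So the quiver is extended Dynkin and $d=m\delta$. If $m>1$ there were no loops, and $(\delta,d-\delta)=0$ contradicts (Q1).
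\end{proof}

\subsection{The topology of the stable locus}

Call $\theta\in\Theta_d$ \emph{generic} if the only vectors $0\le e\le d$ with $\theta\cdot e=0$ are proportional to $d$. In this subsection $d\in\Sigma(Q)$ is not of the form $2d'$ with $p(d')=2$, and $\theta$ is generic.

\begin{prop}\label{p:conn}
The singular locus of $Z_\theta$ has codimension at least four. The variety $N^{\theta\st}$ is connected, and $H^1(N^{\theta\st})=H^2(N^{\theta\st})=0$.
\end{prop}

The proof combines hyperk\"ahler rotation, the projection $N_\lambda\to R$ studied in \cite{CB01}, and Kac's count of representations with an endomorphism \cite{Kac80}.

\begin{proof}
The first assertion follows from (Q1), (Q3) and Lemma \ref{l:num}.

Let $\mu_{\mathbb R}$ be the real moment map. By the Kempf--Ness theorem, $N^{\theta\st}$ is homotopy equivalent to the set of points of $\mu_{\mathbb R}^{-1}(\theta)\cap\mu^{-1}(0)$ with scalar stabilizer. In the same way, the simple locus $N_\lambda^s\subset N_\lambda$ is homotopy equivalent to the set of such points of $\mu_{\mathbb R}^{-1}(0)\cap\mu^{-1}(\lambda)$. Multiplication by a quaternion identifies the two sets for $\lambda=\theta$. So it suffices to treat $N^s_\lambda$ for this $\lambda$. This variety is smooth of pure dimension $D=2\dim R-\dim G+1=d\cdot d-1+2p(d)$.

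Consider pairs $(x,\phi)$ with $x\in R$ and $\phi\in\End(x)$ not scalar. Suppose that $\phi$ has $s$ distinct eigenvalues $c$, and let $e_1,\dots,e_k$ be the dimension vectors of the nonzero spaces $\ker(\phi-c)^j/\ker(\phi-c)^{j-1}$. Then $k\ge\max(s,2)$. The $\phi$ of this Jordan type form a set of dimension $s+\dim G-\sum_j e_j\cdot e_j$. Each of them commutes with a subspace of $R$ of dimension $\sum_j(e_j\cdot e_j+p(e_j)-1)$. Since $\dim R=\dim G+p(d)-1$, the pairs of this type form a set of dimension
\begin{equation}\label{e:pairs}
\dim R+1-(k-s)-\Delta .
\end{equation}

Let $S\subset R$ be an irreducible locally closed set on which $\dim\End(x)=h\ge2$ is constant, and put $c(S)=\dim R+1-\dim S-h$. Applying \eqref{e:pairs} to the general pair over $S$ gives
\[
c(S)\ge(k-s)+\Delta\ge1 .
\]
So $S$ has codimension $c(S)+h-1\ge2$ in $R$. Hence the open set $R^b=\{x:\End(x)=\bC\}$ has complement of codimension at least two.

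Let $\operatorname{pr}:N_\lambda\to R$ be the projection. Its fiber over $x$ is empty or an affine space of dimension $\dim R-\dim G+\dim\End(x)$, and $W=\operatorname{pr}^{-1}(R^b)$ is an affine bundle over $R^b$. Thus $W$ is smooth and connected of dimension $D$, with $H^1(W)=H^2(W)=0$.

Now suppose that $S$ lies in the image of $\operatorname{pr}$, so that $\dim\operatorname{pr}^{-1}(S)=D-c(S)$. If $k>s$ then $c(S)\ge2$. If $k=s$, then the $e_j$ are dimensions of direct summands of $x$. Pairing the equation $\mu=\lambda$ with the corresponding idempotents gives $\lambda\cdot e_j=0$. So the $e_j$ are proportional to $d$, and $c(S)\ge2$ by Lemma \ref{l:num}. Therefore $N_\lambda\setminus W$ has dimension at most $D-2$.

By (Q2) and Lemma \ref{l:num}, the same bound holds for $N_\lambda\setminus N_\lambda^s$. The smooth varieties $W$ and $N_\lambda^s$ thus agree outside codimension two, and have the same cohomology in degrees at most two.
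\end{proof}

The cone $Z_0$ has a basis of Stein neighborhoods of $0$ of the form $B=\{|f_i|<\epsilon^{\deg f_i}\}$, where the $f_i$ are homogeneous generators of $\bC[Z_0]$. If a variety maps to $Z_0$ equivariantly for scaling, then restricting it to $B$ does not change its homotopy type. So Proposition \ref{p:conn} and the Leray spectral sequence give isomorphisms
\begin{equation}\label{e:h2}
H^2(BG)\xrightarrow{\sim}H^2\big([N^{\theta\st}/G]|_B\big),\qquad
\Theta_d\xrightarrow{\sim}H^2(Z_\theta^s|_B),
\end{equation}
the second being $\eta\mapsto c_1(L_\eta)$.

\begin{cor}\label{c:localpic}
Let $(U,u)\to(Z_0,0)$ be an \'etale neighborhood and $L$ a line bundle on $Z_\theta^s\times_{Z_0}U$. After shrinking $U$, we have $L^k\cong L_\eta$ for some $k\ge1$ and some integral $\eta\in\Theta_d$.
\end{cor}
\begin{proof}
Identify a small $B$ with a neighborhood of $u$. By \eqref{e:h2} we can choose $k$ and $\eta$ so that $L'=L^k\otimes L_\eta^{-1}$ has $c_1=0$ over $B$. Take a scaling-equivariant resolution $\tilde Z\to Z_\theta$ which is an isomorphism over $Z^s_\theta$, and extend $L'$ to $\tilde Z\times_{Z_0}U$.

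The kernel of $H^2(\tilde Z|_B)\to H^2(Z^s_\theta|_B)$ is spanned by the exceptional divisors. After increasing $k$ and changing the extension, we may therefore assume that $c_1(L')=0$ in $H^2(\tilde Z|_B,\bZ)$. Since $B$ is Stein with rational singularities, $H^1(\tilde Z|_B,\cO)=0$. By the exponential sequence, $L'$ is analytically trivial over $B$. By relative GAGA, its direct image on $U$ is invertible near $u$ and generates $L'$ along the fiber over $u$. So $L'$ is trivial over a Zariski neighborhood of $u$.
\end{proof}

\section{Variation of stability}\label{s:global}

By (Q3), a 2-Calabi--Yau moduli space is normal, so its connected components are irreducible. Until Section \ref{ss:decomp}, $X$ is a component which contains a simple object and does not have O'Grady type. The simple objects are then dense. Hence, for every $x\in X$, the vector $d_x$ lies in $\Sigma(Q_x)$ and is not of the form $2d'$ with $p(d')=2$.

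Let $\cL$ be a line bundle of weight zero. In a chart at $x$, the group $G$ acts trivially on the fiber of $\cL\otimes L_{\theta_x}^{-1}$ at the origin. As $G$ is reductive, there is an invariant section which is nonzero there. Its zero locus has closed image missing $x$, so
\begin{equation}\label{e:localform}
\cL\cong L_{\theta_x}\quad\text{over a smaller chart.}
\end{equation}
It follows that $X_\cL$ depends only on $(\theta_x)$. By (Q3) it is a projective crepant partial resolution of $X$.

\subsection{Proof of Theorem \ref{t:main}: orientations and line bundles}

Let $X^\circ\subset X$ be the open union of the strata of codimension at most two, and let $\fX^\circ=\pi^{-1}(X^\circ)$. By Lemma \ref{l:duval}, $X^\circ$ has transversal du Val singularities. Let $\rho:\tilde X^\circ\to X^\circ$ be its minimal resolution.

By (Q1), $\fX$ is Cohen--Macaulay. By (Q2), the complement of $\fX^\circ$ has codimension at least two. Writing $j:\fX^\circ\to\fX$ for the inclusion, we get
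\begin{equation}\label{e:hartogs}
j_*j^*\cL=\cL\quad\text{for every line bundle $\cL$ on $\fX$,}
\end{equation}
and likewise over any chart.

\begin{defn}
An \emph{orientation} is an open substack $\fU\subset\fX^\circ$ which, in a chart at each $y\in X^\circ$, is the $\theta$-stable locus for some $\theta\in\Theta_{d_y}$ with $Z_\theta$ smooth.
\end{defn}

An orientation is a $\bC^\times$-gerbe over $\tilde X^\circ$. To give one is to give a locally constant choice of Weyl chamber along the singular locus of $X^\circ$.

\begin{lem}\label{l:orient}
An orientation exists.
\end{lem}
\begin{proof}
Call the component of $M$ containing an object its \emph{class}. Let $y=\bigoplus_iS_i^{\oplus d_i}$ be a singular point of $X^\circ$. The unordered list of classes and multiplicities of the $S_i$ is constant on the connected component of the singular locus through $y$, and it determines $(Q_y,d_y)$. So it suffices to find $\theta'\in\Theta_{d_y}$ in an open Weyl chamber such that $\theta'_i$ depends only on the class of $S_i$.

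Choose one simple object in each class that occurs. Let $T_i$ be the one in the class of $S_i$, and let $x=\bigoplus_iT_i^{\oplus d_i}\in X$. Choose a generic $\theta\in\Theta_{d_x}$. A class containing two distinct simple objects has positive dimension. So there are pairwise distinct simple objects $T_i'$ arbitrarily close to the $T_i$. The point $y'=\bigoplus_iT_i'^{\oplus d_i}$ lies in the chart at $x$ and has the same quiver and dimension vector as $y$.

Let $\theta'$ be the character of $L_\theta$ at $y'$. The weight of the subgroup $\bC^\times$ which scales the $i$th summand is constant as $T'_i$ tends to $T_i$. Hence $\theta'_i$ is the entry of $\theta$ at $T_i$, which depends only on the class. By Proposition \ref{p:conn}, $Z_\theta$ is smooth in codimension two. Over $y'$ it is the product of a surface with a smooth variety, so it is smooth there. By Lemma \ref{l:walls}, $\theta'$ lies in an open Weyl chamber.
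\end{proof}

\begin{lem}\label{l:equiv}
Restriction to an orientation $\fU$ gives an equivalence from the groupoid of weight zero line bundles on $\fX^\circ$ to the groupoid of line bundles on $\tilde X^\circ$. The same holds for an orientation given only over a space \'etale over $X^\circ$.
\end{lem}
\begin{proof}
Suppose that $\cL$ is trivialized on $\fU$. Locally $\cL\cong L_\eta$ by \eqref{e:localform}, and $\eta=0$ by (Q4). The trivialization is then a unit on the minimal resolution, hence a unit on the base. It extends uniquely over the stack because $\pi_*\cO=\cO$. So restriction is fully faithful.

A line bundle on $\tilde X^\circ$ of degree zero on the fiber over $y$ is trivial over a neighborhood of $y$, since the singularities are rational. By (Q4), restriction is therefore essentially surjective \'etale locally on $X^\circ$. The local extensions glue by full faithfulness.
\end{proof}

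\begin{lem}\label{l:extend}
If $\cL^\circ$ is a line bundle of weight zero on $\fX^\circ$, then a positive power of $\cL^\circ$ extends to $\fX$.
\end{lem}
\begin{proof}
Let $U$ be a chart at $x\in X$, let $U^\circ$ be the preimage of $X^\circ$, and choose a generic $\theta\in\Theta_{d_x}$. Since $Z_\theta$ is smooth in codimension two, the $\theta$-stable locus is an orientation over $U^\circ$. Restrict $\cL^\circ$ to it, and extend the result to the smooth variety $Z_\theta^s\times_{Z_0}U$.

By Corollary \ref{c:localpic}, after shrinking $U$ we have $(\cL^\circ)^k\cong L_\eta$ on this orientation. By Lemma \ref{l:equiv}, the isomorphism holds on the whole stack over $U^\circ$. By \eqref{e:hartogs}, $j_*(\cL^\circ)^k$ is isomorphic to $L_\eta$ over $U$. Finitely many charts cover $X$, so $j_*(\cL^\circ)^k$ is a line bundle for sufficiently divisible $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
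Let $f:Y\to X$ be a projective crepant partial resolution and $A$ a relatively very ample line bundle. Put $Y^\circ=f^{-1}(X^\circ)$. Pull $A$ back to a common resolution of $Y^\circ$ and $\tilde X^\circ$, and push its divisor class forward to get a line bundle $\tilde A$ on $\tilde X^\circ$.

Every prime divisor of $Y^\circ$ has discrepancy zero over $X$, so it appears on the smooth crepant model $\tilde X^\circ$. Hence
\[
f_*A^k|_{X^\circ}=\rho_*\tilde A^k\qquad(k\ge0).
\]
The bundle $\tilde A$ is relatively generated outside codimension two, and each exceptional curve of $\rho$ moves in a family sweeping out a divisor. So $\tilde A$ is relatively nef.

Fix an orientation $\fU$. By Lemma \ref{l:equiv}, $\tilde A$ comes from a line bundle $\cL^\circ$ on $\fX^\circ$. In a chart at $y\in X^\circ$, write $\fU$ as the $\theta$-stable locus and $\cL^\circ$ as $L_\eta$. By (Q4),
\begin{equation}\label{e:dominant}
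\text{$\eta$ lies in the closure of the Weyl chamber of $\theta$.}
\end{equation}
So there is a birational morphism $Z_\theta\to Z_\eta$ onto a normal variety, and a power of $\tilde A$ is the pullback of the GIT polarization. It follows that the restriction map $\pi_*(\cL^\circ)^k\to\rho_*\tilde A^k$ is an isomorphism for all sufficiently divisible $k$.

Replacing $A$ by a power, we may assume that this holds for all $k$, and that $\cL^\circ$ extends to a line bundle $\cL$ on $\fX$ (Lemma \ref{l:extend}). The graded algebras $\bigoplus f_*A^k$ and $\bigoplus\pi_*\cL^k$ are then isomorphic over $X^\circ$. Each is the direct image of its restriction to $X^\circ$. For the first, this holds because $Y$ is normal and $Y\setminus Y^\circ$ has codimension at least two, by (Q5). For the second it is \eqref{e:hartogs}. So the algebras are isomorphic, and $Y\cong X_\cL$.
\end{proof}

\subsection{Walls and chambers: Theorem \ref{t:chambers}}

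\begin{proof}[Proof of Theorem \ref{t:chambers}]
There are finitely many strata, and the weights of a line bundle are locally constant along each of them. So $\Theta(X)$ is finite-dimensional and there are finitely many walls. By Lemma \ref{l:walls}, $X_\theta$ is smooth exactly when $\theta$ lies on no wall. (The singular locus of $Z_\theta$ has closed conical image in $Z_0$, so it is visible in every chart.) With Theorem \ref{t:main} this gives the existence criterion. Assume from now on that every wall is a hyperplane.

We claim that the divisorial walls are the walls defined by points of $X^\circ$. By Lemma \ref{l:walls}, this amounts to saying that $X_\eta$ is singular in codimension two if and only if it is singular over $X^\circ$. Singularities over $X^\circ$ have codimension two by Lemma \ref{l:duval}. Conversely, take $\theta$ close to $\eta$ and off the walls. The crepant resolution $X_\theta\to X_\eta$ has an exceptional divisor over any codimension two singular locus, and by (Q5) the image of this divisor meets $X^\circ$. This proves the claim.

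All $\theta\in F$ therefore have the same stable locus over $X^\circ$, which is an orientation $\fU_F$. Apply the proof of Theorem \ref{t:main} to a projective symplectic resolution, using $\fU_F$. By \eqref{e:dominant} the resolution is $X_\theta$ for some $\theta\in\overline F$, and $\theta$ lies on no wall because $X_\theta$ is smooth. The stable locus is constant on each chamber, since no strictly semistable objects occur there. So our map is well defined and surjective.

Finally, let $\theta,\theta'\in F$ lie in different chambers and suppose $X_\theta\cong X_{\theta'}$. Over $X^\circ$ both spaces are the quotient of $\fU_F$. The rational line bundles which $\theta'$ defines on them thus agree outside codimension two, and hence everywhere. So both $\theta$ and $\theta'$ are relatively ample on $X_\theta$. Let $\eta$ be the first point on a wall along the segment from $\theta$ to $\theta'$. It is relatively ample on $X_\theta$, and is pulled back along the birational morphism $X_\theta\to X_\eta$. That morphism is therefore finite, so it is an isomorphism. But $X_\eta$ is singular, a contradiction.
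\end{proof}

To compute $\Theta(X)$ in examples we use the following consequence of Proposition \ref{p:conn}.

\begin{lem}\label{l:detect}
Let $\theta_0\in\Theta(X)$ be such that the singular locus of $X_{\theta_0}$ has codimension at least four. If a class in $H^2(\fX)$ vanishes on the stable locus $\fX^{\theta_0\st}$, then it vanishes on $B\!\Aut(x)$ for every $x\in X$.
\end{lem}
\begin{proof}
Work over a small neighborhood $B$ of $x$, where scaling contracts $\fX|_B$ to $B\!\Aut(x)$. Choose a generic $\theta\in\Theta_{d_x}$ close to $(\theta_0)_x$. The morphism $Z_\theta\to Z_{(\theta_0)_x}$ is an isomorphism over the stable locus, and has no exceptional divisor by (Q5). So the $\theta_0$-stable locus has complement of codimension at least two in the $\theta$-stable locus, which is smooth. The two have the same $H^2$, and we conclude by \eqref{e:h2}.
\end{proof}

\subsection{Components without a simple object}\label{ss:decomp}

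The following was proved for quiver varieties in \cite{CB02,BS21} and for character varieties of punctured spheres in \cite{Shu25}. For a single component it is a formal consequence of normality.

\begin{prop}
Every component $X$ of a 2-Calabi--Yau moduli space is isomorphic, by direct sum, to a product $\prod_i\Sym^{n_i}X_i$, where the $X_i$ are distinct components containing simple objects. If $\dim X_i>2$ then $n_i=1$.
\end{prop}
\begin{proof}
The images of products of simple loci cover $X$, so one of them is dense. The corresponding morphism $\prod_i\Sym^{n_i}X_i\to X$ is finite and surjective. By the Krull--Schmidt theorem it is injective over that dense set. Its source is irreducible and $X$ is normal, so it is an isomorphism.

If $\dim X_i>2$, two distinct simple objects of $X_i$ are joined by at least two arrows in their quiver. Their sum therefore deforms to a simple object. Since every point of $X$ has length at least $\sum n_i$, this forces $n_i=1$.
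\end{proof}

Locally, a projective symplectic resolution of a product is a product of resolutions \cite[Section 3.5]{KS24}. The germ of each factor is locally constant in the other variables, so the same holds globally. Resolutions of symmetric powers of du Val surfaces are classified in \cite[Section 4.2]{KS24}. Thus Theorem \ref{t:chambers} classifies the projective symplectic resolutions of every component with no factor of O'Grady type.

\section{Examples}\label{s:examples}

\subsection{Character varieties}\label{ss:char}

We recall the quiver description of \eqref{e:char}, from \cite{CBS06} and \cite[Theorem 3.6]{ST19}. Let $\xi_{j,1},\dots,\xi_{j,\ell_j}$ be the roots of the minimal polynomial of $C_j$, with repetition. The quiver has a central vertex $0$ with $g$ loops, and for each $j$ a leg with vertices $(j,1),\dots,(j,\ell_j-1)$. For $\beta\in\bZ^I$ put $\beta_{j,0}=\beta_0$, $\beta_{j,\ell_j}=0$ and $m_{j,i}(\beta)=\beta_{j,i-1}-\beta_{j,i}$. Then $\alpha$ and $q$ are defined by
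\[
\alpha_0=n,\qquad\alpha_{j,i}=\operatorname{rank}\prod_{h\le i}(A-\xi_{j,h})\quad(A\in C_j),\qquad
q^\beta=\prod_{j,i}\xi_{j,i}^{-m_{j,i}(\beta)} .
\]
Let $\cA$ be the category of finite-dimensional modules for the multiplicative preprojective algebra $\Lambda^q$ on which the $g$ loops act invertibly. The moduli space of its objects of dimension $\alpha$ is $X$. It is irreducible \cite[Theorem A]{Shu26}, and the hypothesis of Theorem \ref{t:char} says that it contains a simple object. We assume $n\ge2$, the case $n=1$ being trivial.

An object of $\cA$ of dimension $\beta$ gives a local system of rank $\beta_0$ on a compact Riemann surface $C$ minus $r$ points. Its $j$th monodromy has characteristic polynomial $\prod_i(t-\xi_{j,i})^{m_{j,i}(\beta)}$. When the maps along the legs toward the center are injective, the object is a \emph{filtered local system}: there is a flag at each puncture, on whose graded pieces the monodromy acts by the scalars $\xi_{j,i}$.

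Choose exponents $\lambda_{j,i}$ with $\exp(-2\pi\sqrt{-1}\lambda_{j,i})=\xi_{j,i}$, taking equal exponents for equal eigenvalues. Deligne's extension \cite{Del70} with these exponents gives an analytic vector bundle $\cE$ on $C\times\fM$. On an object of dimension $\beta$ its degree is
\[
\deg\beta=-\sum_{j,i}\lambda_{j,i}m_{j,i}(\beta).
\]
Note that $K$ is the set of $\beta\in\bZ^I$ with $\deg\beta\in\bZ$.

Given rational weights $0\le w_{j,1}<\dots<w_{j,\ell_j}<1$ and $\beta\in K$ with $\beta_0>0$, define on $K$
\[
\deg_w\gamma=\deg\gamma+\sum_{j,i} w_{j,i}m_{j,i}(\gamma),\qquad
\theta_w(\gamma)=\deg_w\gamma-\frac{\gamma_0}{\beta_0}\deg_w\beta .
\]
Then $\theta_w$ is positive on nonzero objects supported on the legs. The kernels of the maps to the center form a subobject supported on the legs, so $\theta_w$-stable objects of dimension $\beta$ are filtered local systems. For the same reason it suffices to test stability on local subsystems with their induced flags. Thus the Riemann--Hilbert correspondence identifies the moduli space of these objects, analytically, with the moduli space $M_{\mathrm{dR}}(\lambda)$ of $w$-stable parabolic connections of type $\beta$ and degree $\deg\beta$ whose residues act on the graded pieces by the $\lambda_{j,i}$ (compare \cite{Yam08}).

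We need the following theorem, which is proved by Markman's method \cite{Mar02}. Related statements are in \cite{LL24} and \cite[Theorem 4.1]{Mel25}.

\begin{thm}[{\cite[Section 6.1]{Kom14}}]\label{t:taut}
Fix a type $\beta$, a degree coprime to $\gcd(\beta)$, and generic weights. For all exponents $\lambda$ compatible with the degree, $M_{\mathrm{dR}}(\lambda)$ is smooth and its cohomology is independent of $\lambda$. This cohomology is generated as a ring by the K\"unneth components of the Chern classes of a universal bundle and the Chern classes of its flags.
\end{thm}

The theorem does not apply to $\alpha$ when $\alpha$ is divisible in $K$. We get around this by adding a puncture.

\begin{prop}\label{p:linear}
Suppose that $\alpha$ is not of the form $2\beta$ with $\beta\in K$ and $p(\beta)=2$. Then $\alpha^\perp\to\Theta(X)$ is surjective.
\end{prop}
\begin{proof}
Let $\cL$ be a line bundle of weight zero on $\fX$. Choose general weights $w$, so that $\theta_w$ vanishes on a vector $0<\gamma<\alpha$ of $K$ only if $\gamma$ is proportional to $\alpha$. By Lemma \ref{l:num}, the singular locus of $X_{\theta_w}$ has codimension at least four. Write $\fX^s$ and $X^s$ for the $\theta_w$-stable loci in the stack and in $X_{\theta_w}$. Let $\cV_v$, for $v\in I$, be the universal bundles on $\fX$. Call a class \emph{tautological} if it is a polynomial in their Chern classes and the K\"unneth components of those of $\cE$.

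\emph{Step 1: $c_1(\cL)$ is tautological on $\fX^s$.} Add a puncture whose flag is a line $\ell\subset V_0$ in the fiber, with both exponents zero and with weights $0<\epsilon$. The new dimension vector $\alpha^+$ has an entry $1$, and $p(\alpha^+)=p(\alpha)+n-1$. For small general $\epsilon$, Theorem \ref{t:taut} applies to the moduli space $X^+$ of stable filtered local systems of type $\alpha^+$.

The monodromy at the new puncture, minus the identity, is a section of the rank $n-1$ bundle $\Hom(V_0/\ell,\ell)$ on $X^+$. Since $\epsilon$ is small, its zero scheme contains, as an open subscheme, the $\bP^{n-1}$-bundle $P\to X^s$ of all lines in $V_0$. As $P$ is smooth of codimension $n-1$, its normal bundle is $\Hom(V_0/\ell,\ell)=\Omega_{P/X^s}$.

Represent $\cL$ on $X^s$ by a divisor, pull this back to $P$, and take its Zariski closure in $X^+$. The resulting class $\zeta\in H^{2n}(X^+)$ satisfies
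\[
\zeta|_P=c_1(\cL)\,c_{n-1}(\Omega_{P/X^s})
\]
by the self-intersection formula. Pull this back to the projective bundle $\bP(\cV_0)\to\fX^s$ and integrate along the fibers. The right side gives $(-1)^{n-1}n\,c_1(\cL)$. For the left side, normalize the universal family on $X^+$ by trivializing $\ell$. Theorem \ref{t:taut} expresses the pullback of $\zeta$ as a polynomial in $c_1(\cO(1))$ with tautological coefficients. Its fiber integral is tautological by the projective bundle formula.

\emph{Step 2: tautological classes have linear weights.} By Step 1, there is a class
\[
\tau=\sum_va_v\,c_1(\cV_v)+b\int_C\operatorname{ch}_2(\cE)+(\text{products of classes of degree one})\ \in H^2(\fX)
\]
which agrees with $c_1(\cL)$ on $\fX^s$. By Lemma \ref{l:detect}, the two agree on $B\!\Aut(x)$ for every $x\in X$. Write $x=\bigoplus_iS_i\otimes W_i$, with $S_i$ simple of dimension $\beta_i$. On $B\!\Aut(x)$ the classes of degree one vanish, and $\cE=\bigoplus_i\cE_{S_i}\boxtimes W_i$. So $\tau$ restricts to
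\[
\sum_i\big(a\cdot\beta_i+b\deg\beta_i\big)\,c_1(W_i).
\]
Thus the characters of $\cL$ at all points come from a single rational linear function on $K$. This function vanishes on $\alpha$ because $\cL$ has weight zero, and it extends to $\bQ^I$.
\end{proof}

\begin{lem}\label{l:globalroots}
A vector $\beta\in\bN^I$ is a root lying in $K$ if and only if there is a semisimple $z\in\cA$ of dimension $\beta$ such that $d_z$ is a root of $Q_z$.
\end{lem}
\begin{proof}
Dimension vectors of simple $\Lambda^q$-modules are roots lying in $K$ \cite{CBS06,ST19}. So the condition is sufficient by Lemma \ref{l:roots}.

Conversely, let $\beta\in K$ be a positive root. A divisible root is imaginary, and integral vectors on the ray of an imaginary root are roots. So we may assume that $\beta$ is indivisible in $K$, that is, $\deg\beta$ is coprime to $\gcd(\beta)$.

If $\beta_0=0$, then $\beta$ is the indicator vector of an interval in a leg, and the relations can be solved one vertex at a time. The composition factors of a solution are consecutive subintervals. So $Q_z$ has type $A$ and $d_z=(1,\dots,1)$.

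If $\beta_0>0$, then all $m_{j,i}(\beta)\ge0$, since reflections along the legs permute these numbers and keep $\beta$ positive. For general exponents $\lambda'$ of the same degree there is a local system of type $\beta$. In genus zero this is \cite[Theorem 1.3]{CB04}, and in positive genus it holds because every matrix of determinant one is a commutator. Such a local system is irreducible, so $M_{\mathrm{dR}}(\lambda')$ is nonempty. By Theorem \ref{t:taut}, so is $M_{\mathrm{dR}}(\lambda)$. Hence there is a $\theta_w$-stable object of dimension $\beta$. If $z$ is its semisimplification, then $d_z$ is a root by (Q3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:char}]
Suppose $\alpha=m\beta$ with $\beta\in K$ and $m\ge2$. Then $\beta$ is a root, so there is a semisimple object $z$ of dimension $\beta$, and $x=z^{\oplus m}$ lies in $X$. For $m=2$ this gives the description of O'Grady type. Part (a) now follows from Theorem \ref{t:main} and Proposition \ref{p:linear}.

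For (b), if $\alpha$ is indivisible in $K$, then a general $\theta\in\alpha^\perp$ has no strictly semistable objects, and $X_\theta$ is a symplectic resolution. If $\alpha$ is divisible and $x$ is as above, then $e=d_x/m$ gives a root splitting whose wall is all of $\Theta(X)$. By Theorem \ref{t:chambers} there is then no resolution outside O'Grady type. In O'Grady type, take $\theta$ general. The singular points of $X_\theta$ are sums of two stable objects of dimension $\alpha/2$. Locally $X_\theta$ is thus either a transversal $A_1$ singularity or the quiver variety for one vertex, two loops and dimension two. Blowing up the reduced singular locus gives a symplectic resolution \cite{LS06,BS21}.

For (c), a root splitting of some $d_x$ maps to a root splitting of $\alpha$ in $K$ with the same pairing, by Lemma \ref{l:globalroots}. Conversely, given $\alpha=\beta+\gamma$, choose $z$ and $z'$ of dimensions $\beta$ and $\gamma$ as in that lemma. Then $d_z+d_{z'}$ is a root splitting at $z\oplus z'\in X$. So the stated arrangement is the preimage of the arrangement of walls under the surjection $\alpha^\perp\to\Theta(X)$, and likewise for divisorial walls. Theorem \ref{t:chambers} completes the proof.
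\end{proof}

In Example \ref{ex:unip} we have $q=1$ and $\alpha=(n;n-1,\dots,1)$. Irreducible local systems exist: take the first handle irreducible and solve the relation using the second. Write $\theta(\beta)=\sum_iw_im_i(\beta)$ with $\sum_iw_i=0$. The splittings with one root supported on the leg give the walls $w_i=w_j$, which are divisorial. The other splittings correspond to subsets $S\subset\{1,\dots,n\}$, and have $(\beta,\gamma)=-(2g-1)|S|(n-|S|)\le-3$. This gives the stated description.

\subsection{Locally projective resolutions that are not projective}

In Example \ref{ex:six}, the eigenvalues are $\pm\sqrt{-1}$ and $\alpha=(2;1^6)$. No root supported on a leg lies in $K$. A root $(1;1_S)$, for $S\subset\{1,\dots,6\}$, lies in $K$ exactly when $|S|$ is odd. So there are sixteen root splittings, each with $(\beta,\gamma)=-4$, and no wall is divisorial. By Theorem \ref{t:char}, the projective symplectic resolutions correspond to the chambers of sixteen hyperplanes through the origin of $\bQ^6$. There are at most $2\sum_{i=0}^5\binom{15}{i}=9888$ such chambers.

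Each splitting gives one isolated singular point, modeled on the minimal nilpotent orbit closure of $\mathfrak{sl}_4$. Each of these has two projective symplectic resolutions. By \cite[Section 3.6]{KS24} the choices glue freely, giving $2^{16}$ locally projective resolutions.

The additional resolutions are not projective in the analytic sense either. Indeed, $\alpha$ is indivisible, so Theorem \ref{t:taut} applies to the small resolution $X_{\theta_w}$. Every class in $H^2$ of the smooth locus of $X$ is thus tautological. By Step 2 above, the degrees of an analytic line bundle on the sixteen exceptional fibers are given by a linear $\theta$, so a relatively ample one determines a chamber.

Kaplan and Schedler encode the obstruction to projectivity in a gerbe, and show that it vanishes for symplectic quotient singularities \cite[Section 3.3]{KS24}. This example shows that it can have infinite order on an affine symplectic variety.

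\subsection{Multiplicative quiver varieties}\label{ss:mqv}

Let $Q$, $q$, $\theta$ and $\alpha$ be arbitrary. Let $X$ be a component of the multiplicative quiver variety $\mathcal M_{q,\theta}(Q,\alpha)$ which contains a stable module, and suppose that $\alpha$ is not $2\beta$ with $q^\beta=1$ and $p(\beta)=2$. By Theorem \ref{t:main}, every projective crepant partial resolution of $X$ is a GIT quotient of the corresponding variety of $\theta$-semistable $\Lambda^q$-modules, with respect to an equivariant line bundle.

To replace line bundles by characters one needs the analogue of Step 1 above. This is provided by the main theorem of McGerty and Nevins \cite{MN21}, which states that the pure cohomology of a connected open subset of the stable locus of a multiplicative quiver variety is generated by Chern classes of the universal bundles. We have not checked its proof, and nothing above depends on it.

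\begin{cor}
Granting this theorem, every projective crepant partial resolution of $X$ is a component of $\mathcal M_{q,\theta'}(Q,\alpha)$ for some $\theta'$ close to $\theta$.
\end{cor}
\begin{proof}
Write the resolution as $X_\cL$, and take a general $\theta_0\in\alpha^\perp$. By Lemma \ref{l:num}, $\theta_0$ satisfies the hypothesis of Lemma \ref{l:detect}. On the $\theta_0$-stable locus, $c_1(\cL)$ is algebraic, hence pure, hence equal to $c_1(L_\eta)$ for some $\eta\in\alpha^\perp$. By Lemma \ref{l:detect}, $X_\cL=X_\eta$. Take $\theta'=\theta+\epsilon\eta$ for small $\epsilon>0$.
\end{proof}

\end{document}
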